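\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\bR}{{\rm\bf R}}
\newcommand{\bZ}{{\rm\bf Z}}
\newcommand{\bdy}{\partial}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\proof}[1]{\noindent{\bf Proof#1:\ }}

\title{Symplectic logarithmic transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which logarithmic transforms of positive multiplicity along a
Lagrangian torus are symplectic operations, when the torus complement has
$b^+\ge2$. Apart from Luttinger's surgeries, they are exactly those with a
homologically essential core. The existence half needs no assumption on $b^+$
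and no cusp neighborhood. In symplectic $4$-manifolds with $b_1=0$, the same
construction realizes every gluing of two complements of essential Lagrangian
tori, and replaces any negative torus or negative definite cycle of spheres by
an elliptic fibration.
\end{abstract}

Many interesting smooth $4$-manifolds are made by cutting and pasting complex
surfaces, so one would like to know which of these operations respect a
symplectic structure. Gompf~\cite{Go} treated sums along surfaces, and
Symington~\cite{Sy} treated the rational blowdown of Fintushel and
Stern~\cite{FS}. The logarithmic transform, in which a neighborhood of a torus
is removed and reglued, is less predictable: it is sometimes symplectic and
sometimes not. In this paper we give a necessary and sufficient condition in
the case of a Lagrangian torus.

Two kinds of logarithmic transform are well known to be symplectic. The first
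is Luttinger's surgery~\cite{Lu,ADK}, which has multiplicity one and applies to
every Lagrangian torus. The second has arbitrary multiplicity but requires a
nodal fiber next to the torus, so that the transform can be rewritten as
blowups followed by a rational blowdown~\cite{FS,Sy}. This is how Symington
obtained symplectic forms on all the homotopy $K3$ surfaces of Gompf and
Mrowka~\cite{GM}. On the other hand, surgeries of higher multiplicity on
Lagrangian tori are a standard source of manifolds with no symplectic
structure~\cite{FPS}.

Theorem~\ref{log.thm} shows that the nodal fiber is not needed. What separates
the two kinds of behavior is the real homology class of the core torus. In
particular, if $b_1=0$, every transform of positive multiplicity along an
essential Lagrangian torus is symplectic, however the torus is knotted. For
the $K3$ surface and the $4$-torus the criterion decides whether the resulting
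smooth manifold has any symplectic structure inducing its orientation.

The existence statement is a case of a general surgery along torus bundles,
Theorem~\ref{replace.thm}. As in~\cite{Sy}, the boundary of the piece being
removed has a collar fibered by Lagrangian tori. A filling by Lagrangian tori
would have to match an integral affine structure, which is a strong
restriction. Instead we perturb the form until the fibers are symplectic, after
which the affine structure plays no part. We state the results in
Section~\ref{log.sec}, describe the perturbation in Section~\ref{perturb.sec}
and the local models in Section~\ref{model.sec}, and give the proofs in
Section~\ref{proof.sec}.

\begin{rmk} \rm
The ingredients come from earlier work. Perturbing an essential Lagrangian
surface to a symplectic one is due to Gompf~\cite{Go}, and the construction of
forms on fibrations is due to Thurston~\cite{Th} and Gompf~\cite{GS}. Ding and
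Geiges~\cite{DG} used elliptic fibrations as weak fillings of torus bundles.
Cavalcanti and Wensink~\cite{CW} perturb and then perform surgery near tori to
pass from generalized complex to symplectic structures. The obstruction
combines results of Morgan, Mrowka and Szab\'o~\cite{MMS} and of
Taubes~\cite{Ta1,Ta2}, as in~\cite{FPS}.

The paper falls short of the larger problems behind it. It does not decide
whether cohomologous symplectic forms on a closed $4$-manifold must be
symplectomorphic. For tori that are symplectic rather than Lagrangian it gives
only a sufficient condition (Remark~\ref{symp.rmk}).
\end{rmk}

A surface is {\it essential} if its real homology class is nonzero.

\section{The symplectic logarithmic transform} \label{log.sec}

Let $T$ be a Lagrangian torus in a closed connected symplectic $4$-manifold
$(X,\om)$, and let $M$ be the complement of the interior of a Weinstein
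neighborhood $T\times D^2$. The meridian $\mu$ and the Lagrangian push-offs of
loops in $T$ give a splitting $H_1(\bdy M;\bZ)=\bZ\mu\oplus H_1(T;\bZ)$. For a
primitive class $m=p\mu+\gamma$ with $p\ge1$, let
\[
X_m=M\cup (T^2\times D^2),
\]
glued so that $\bdy D^2$ represents $m$. This is a logarithmic transform of
{\it multiplicity} $p$, and $T_m=T^2\times\{0\}$ is its {\it core}. In the
exact sequence
\begin{equation} \label{core.eq}
H_2(X_m;\bR)\longrightarrow H_2(X_m,M;\bR)\cong\bR\longrightarrow H_1(M;\bR)
\end{equation}
the first map is intersection with $T_m$ and the second sends $1$ to $m$. Hence
$T_m$ is essential if and only if $m=0$ in $H_1(M;\bR)$.

\begin{defn}
The transform $X_m$ is {\bf symplectic} if it carries a symplectic form whose
restriction to $M$ is homotopic to $\om$ through nondegenerate $2$-forms.
\end{defn}

This definition is deliberately weak, which makes the obstruction stronger. The
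forms that we construct can be taken arbitrarily $C^\infty$-close to $\om$
outside a collar of $\bdy M$.

\begin{thm} \label{log.thm}
If $p=1$, or if the core $T_m$ is essential, then the logarithmic transform
$X_m$ is symplectic. If $b^+(M)\ge2$, the converse holds.
\end{thm}

The hypothesis $b^+(M)\ge2$ is automatic when $b^+(X)\ge3$.

\begin{cor} \label{b1.cor}
If $b_1(X)=0$ and $T$ is essential, then every logarithmic transform of
positive multiplicity along $T$ is symplectic.
\end{cor}

Indeed, in this case $H_1(M;\bR)=0$, so every core is essential.

\begin{cor} \label{cy.cor}
Suppose $c_1(X,\om)=0$ and $b^+(M)\ge2$. Then the oriented smooth manifold
$X_m$ admits a symplectic structure if and only if $p=1$ or $T_m$ is essential.
\end{cor}

To state the general surgery we need two definitions. A compact symplectic
$4$-manifold $(M,\om)$ has a {\it Lagrangian collar} if $\bdy M$ has a collar
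$U$ on which $\om$ is exact, together with a fibration
$\pi:U\to S\times(-1,0]$ by Lagrangian tori. Here $S$ is a union of circles and
$\bdy M=\pi^{-1}(S\times\{0\})$. An {\it elliptic fibration} $\pi:W\to B$ is a
map from a compact oriented $4$-manifold to a compact orientable surface that
is a torus bundle away from finitely many interior fibers, each of which is
nodal or multiple (Examples~\ref{nodal.ex} and~\ref{multiple.ex}).

\begin{thm} \label{replace.thm}
Let $(M,\om)$ have a Lagrangian collar $U$, let $W$ be an elliptic fibration,
and let $Z=M\cup W$ be a closed oriented manifold obtained by a
fiber-preserving gluing. Suppose that the fiber of each component of $W$ is
essential in $Z$. Then $Z$ has symplectic forms that make the fibers of $W$
symplectic, are homotopic to $\om$ on $M$ through nondegenerate forms, and are
arbitrarily $C^\infty$-close to $\om$ on $M-U$.
\end{thm}

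Neither $M$ nor $W$ need be connected. Since a symplectic fiber is essential,
the homological hypothesis cannot be dropped.

\begin{cor} \label{cusp.cor}
Let $(X,\om)$ be closed with $b_1(X)=0$. Let $D\subset X$ be a symplectic torus
of negative square, or a negative definite cycle of symplectic spheres meeting
$\om$-orthogonally. Then a neighborhood of $D$ can be replaced, in the
symplectic category, by any connected elliptic fibration $W$ with $b_1(W)=0$
and the same fibered boundary. A simply connected such $W$ always exists.
\end{cor}

These configurations resolve the simple elliptic and cusp singularities. There
is no restriction on the self-intersections, although a simple elliptic
singularity of degree greater than $9$ has no complex smoothing~\cite{Pi}.

Finally, the symplectic sum of~\cite{Go} matches meridian with meridian. For
Lagrangian tori this requirement can be removed.

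\begin{thm} \label{sum.thm}
Let $M_1$ and $M_2$ be the complements of Lagrangian tori $T_1\subset X_1$ and
$T_2\subset X_2$, and let $Z=M_1\cup M_2$ be glued by any orientation-reversing
diffeomorphism of the boundaries. If the Lagrangian push-offs of $T_1$ and
$T_2$ are both essential in $Z$, then $Z$ is symplectic. This holds for every
gluing if $b_1(X_i)=0$ and $T_i$ is essential in $X_i$ for $i=1,2$.
\end{thm}

\section{Perturbing Lagrangian fibers} \label{perturb.sec}

Each of our symplectic forms is a combination of three closed forms. The first
is the given form, cut off across the collar. The second gives area to the
fibers, and the third is pulled back from the base.

\begin{lem} \label{three.lem}
Let $Z=M_0\cup V$ be a closed oriented $4$-manifold written as a union of two
compact sets. Let $\hat\om,\eta,\tau$ be closed $2$-forms on $Z$ such that
\begin{enumerate}
\item[(a)] $\hat\om\wedge\hat\om>0$ on $M_0$;
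\item[(b)] $\tau\wedge\tau=0$, $\tau\wedge\hat\om=0$ and $\tau\wedge\eta\ge0$ on $Z$;
\item[(c)] at each point of $V$, either $\tau\wedge\eta>0$, or else $\hat\om=0$
and $\eta\wedge\eta>0$.
\end{enumerate}
Then for every sufficiently small $\eps>0$ and every sufficiently large $K$,
depending on $\eps$, the form $\Omega=\hat\om+\eps\eta+K\tau$ is symplectic. On
$M_0$ the straight path from $\hat\om$ to $\Omega$ consists of symplectic forms.
\end{lem}

\proof{}
By (b),
\begin{equation} \label{square.eq}
\Omega\wedge\Omega=(\hat\om+\eps\eta)^2+2K\eps\,\tau\wedge\eta ,
\end{equation}
and the last term is nonnegative. By (a) we can choose $\eps$ so that
$(\hat\om+t\eps\eta)^2>0$ on $M_0$ for all $t\in[0,1]$. Applying
(\ref{square.eq}) with $(t\eps,tK)$ in place of $(\eps,K)$ proves the last
statement. For this fixed $\eps$, the open sets $\{\Omega\wedge\Omega>0\}$
increase with $K$. They all contain $M_0$, and by (c) their union contains $V$.
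Since $Z$ is compact, one of them is all of $Z$.
\hfill$\square$
\medskip

The form $\hat\om$ always arises in the same way. Let $U$ be a Lagrangian
collar with coordinate $t\in(-1,0]$, and write $\om=d\lambda$ on $U$. Choose a
function $\chi(t)$ equal to $1$ for $t\le-\frac12$ and to $0$ for
$t\ge-\frac14$, and set
\begin{equation} \label{cut.eq}
\hat\om=\om\ \hbox{ on } M-U,\qquad \hat\om=d(\chi\lambda)\ \hbox{ on } U.
\end{equation}
This form extends by zero over anything glued to $\bdy M$. Because $\chi$ is
constant on each fiber and the fibers are Lagrangian, $\hat\om$ vanishes on
every fiber. Hence its wedge product with any $2$-form pulled back from the
base is zero.

\section{Model neighborhoods} \label{model.sec}

All angular coordinates are defined mod $1$. The first three examples are
Lagrangian collars, and the last two are the exceptional fibers of an elliptic
fibration.

\begin{example} \label{lag.ex} \rm
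{\bf A Lagrangian torus.}
A Weinstein neighborhood is $T^2\times D^2$ with the exact form
$dp_1\wedge dq_1+dp_2\wedge dq_2$. Projection to the punctured $(p_1,p_2)$-disk
gives the complement of a smaller neighborhood a Lagrangian collar. On the
boundary the fibration is the angular coordinate $\phi$ of the disk. It
satisfies $\int_\mu d\phi=1$ and is constant on Lagrangian push-offs.
\end{example}

\begin{example} \label{nil.ex} \rm
{\bf A symplectic torus of square $-n<0$.}
By the symplectic neighborhood theorem, a punctured neighborhood is
$(u_0,u_1)\times Y$ with the form $d(u\alpha)$. Here $u_0>0$, and $Y$ is a
circle bundle over the $(x,y)$-torus with a connection form $\alpha$ such that
$d\alpha=n\,dx\wedge dy$. The form
\[
d(u\alpha)=du\wedge\alpha+nu\,dx\wedge dy
\]
vanishes on the tori where $u$ and $y$ are constant. So $(u,y)$ defines a
Lagrangian collar.
\end{example}

\begin{example} \label{cycle.ex} \rm
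{\bf A cycle of spheres.}
In~\cite{Sy} a neighborhood of a symplectic sphere is modeled by the boundary
reduction of $A\times T^2\subset T^*T^2$, where $A$ is a neighborhood of an
edge in a plane polygon. Two such models are plumbed by an integral affine
identification of corners. Plumbing cyclically gives a model for a cycle $D$
of spheres with prescribed areas and self-intersections. By the neighborhood
theorem for $\om$-orthogonal configurations~\cite{Sy}, this model describes a
neighborhood $N$ of $D$. Away from $D$ it is fibered over an annulus by the
Lagrangian tori $\{pt\}\times T^2$. If the intersection matrix of $D$ is
nondegenerate, then $H^2(N,\bdy N;\bR)\to H^2(N;\bR)$ is onto, so $\om$ is
exact near $\bdy N$. The complement of $N$ then has a Lagrangian collar.
\end{example}

\begin{example} \label{nodal.ex} \rm
{\bf A nodal fiber.}
A fiber is nodal if it has a neighborhood isomorphic, as a fibration of an
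oriented manifold, to a neighborhood of an irreducible fiber with one node in a
K\"ahler elliptic surface. A K\"ahler form $\eta$ is positive on the fibers,
and $\eta\wedge\eta>0$ at the node. Passing to the conjugate complex structure
reverses the orientations of both fiber and base, so such a form exists for
either orientation of the fibers.
\end{example}

\begin{example} \label{multiple.ex} \rm
{\bf A multiple fiber.}
The model is $T^2\times D^2$, oriented by the coordinates $(x,y,z)$, with
\[
\pi(x,y,z)=z^p e^{2\pi i(kx+ly)},\qquad \gcd(p,k,l)=1,\quad p\ge1 .
\]
A regular fiber is a $p$-fold cover of the core $z=0$. Write
$z=|z|e^{2\pi i\psi}$ and put
\[
\eta=dx\wedge dy,\qquad \tau=d(|z|^2)\wedge(p\,d\psi+k\,dx+l\,dy).
\]
Both forms are smooth and closed, including along the core, and $\eta$ orients
the fibers. Away from the core, $\tau$ is the pullback of an area form on the
punctured disk. We have $\tau\wedge\tau=0$ and $\tau\wedge\eta>0$ everywhere.
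Replacing $(x,y,z,\pi)$ by $(-x,y,\bar z,\bar\pi)$ gives a model of the same
kind with the opposite orientation of the fibers.
\end{example}

Over a small disk, the preimage in each of the last two examples has
$H^2(\,\cdot\,;\bR)\cong\bR$, detected by the integral over a regular fiber.
The same is true near a regular fiber.

\section{Proofs of the theorems} \label{proof.sec}

\proof{ of Theorem~\ref{replace.thm}}
Extend $\pi$ over the collar to a map $W\cup U\to B'=B\cup (S\times(-1,0])$, and
put
\[
B_1=B\cup (S\times[-\tfrac34,0]),\qquad B_2=B\cup (S\times[-\tfrac12,0]).
\]
Finitely many nonzero linear functions on $H^2(Z;\bR)$ can be made nonzero
simultaneously. So there is a class $\theta\in H^2(Z;\bR)$ that is nonzero on
the fiber $F$ of each component of $W$. Orient the fibers so that
$\theta(F)>0$, and orient $B'$ so that fiber and base together give the
orientation of $Z$.

We construct $\eta$ by Thurston's method~\cite{Th}. Cover $B_1$ by finitely
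many small open disks $D_j\subset B'$, so that each exceptional value lies in
the closure of exactly one of them. On $\pi^{-1}(D_j)$ choose a closed form
$\eta_j$ that is positive on the fibers and has integral $\theta(F)$ over a
regular fiber. Near an exceptional fiber, take a positive multiple of the form
in Example~\ref{nodal.ex} or~\ref{multiple.ex}. Fix a closed form $\eta_0$
representing $\theta$. By the last paragraph of Section~\ref{model.sec} we have
$\eta_j=\eta_0+d\beta_j$ for $1$-forms $\beta_j$. Choose functions
$\rho_j\ge0$, compactly supported in $D_j$, whose sum is $1$ near $B_1$. Then
\[
\eta=\eta_0+d\Big(\sum_j(\rho_j\circ\pi)\beta_j\Big)
\]
is a closed form on $Z$. On each fiber over $B_1$ it agrees with
$\sum_j\rho_j\eta_j$, and so it is positive there. Near an exceptional fiber it
equals the chosen model form.

Next let $\sigma$ be a nonnegative $2$-form on $B'$ that is supported in $B_1$
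and positive on $B_2$. At the image of a multiple fiber we allow $\sigma$ to be
singular, and require that $\pi^*\sigma$ agree nearby with the form $\tau$ of
Example~\ref{multiple.ex}. Then $\tau=\pi^*\sigma$ extends to a smooth closed
form on $Z$. Define $\hat\om$ by~(\ref{cut.eq}). Let $V=\pi^{-1}(B_2)$, and let
$M_0$ be the closure of $Z-V$.

We check the hypotheses of Lemma~\ref{three.lem}. Condition (a) holds because
$\hat\om=\om$ on $M_0$. Condition (b) holds because $\tau$ comes from the base,
$\hat\om$ vanishes on the fibers, and $\eta$ is positive on the fibers over the
support of $\sigma$. On $V$ we have $\tau\wedge\eta>0$ except at the nodes,
where $\hat\om=0$ and $\eta$ is K\"ahler. This is (c).

So $\Omega=\hat\om+\eps\eta+K\tau$ is symplectic. It restricts to $\eps\eta$ on
the fibers of $W$, and equals $\om+\eps\eta$ on $M-U$. It is homotopic to $\om$
through nondegenerate forms on $M_0$, and hence on $M$, since $M$ deformation
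retracts to $M_0$.
\hfill$\square$
\medskip

For the converse in Theorem~\ref{log.thm} we use two facts about
Seiberg--Witten invariants.

\begin{itemize}
\item[(T)] Let $(Z,\Omega)$ be closed and symplectic with $b^+(Z)\ge2$, and let
$\fs_\Omega$ be its canonical spin$^c$ structure. Then $SW(\fs_\Omega)=\pm1$.
If $SW(\fs_\Omega+e)\ne0$, where $e\in H^2(Z;\bZ)$, then
$e\cdot[\Omega]\ge0$, with equality only for $e=0$~\cite{Ta1,Ta2}.
\item[(MMS)] Let $M$ have boundary $T^3$ and $b^+(M)\ge2$, and let $\fs$ be a
spin$^c$ structure on $M$ with $c_1(\fs)|_{\bdy M}=0$. Then there is a
homomorphism $\Phi_{\fs}:H_1(\bdy M;\bZ)\to\bZ$ with the following property.
For each primitive $m$, the number $\Phi_{\fs}(m)$ is, up to sign, the sum of
the Seiberg--Witten invariants of all extensions of $\fs$ to the filling of $M$
with meridian $m$~\cite{MMS}.
\end{itemize}

\proof{ of Theorem~\ref{log.thm}}
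If $p=1$, the transform is a Luttinger surgery, and $X_m$ has a symplectic form
equal to $\om$ on $M$~\cite{Lu,ADK}.

Suppose that $T_m$ is essential. Give $M$ the collar of Example~\ref{lag.ex}.
Choose linear coordinates $(x,y,\psi)$ on $\bdy M=T^3$ in which the
$\psi$-circle represents $m$. Then $\phi=p\psi+kx+ly$ with $\gcd(p,k,l)=1$. So
the fibration of $\bdy M$ extends over $W=T^2\times D^2$ as in
Example~\ref{multiple.ex}. Its regular fiber represents $\pm p[T_m]$, which is
nonzero in $H_2(X_m;\bR)$. Theorem~\ref{replace.thm} now shows that $X_m$ is
symplectic.

For the converse, assume that $b^+(M)\ge2$ and that $T_m$ is not essential. Let
$\fs$ be the canonical spin$^c$ structure of $\om|_M$. Its Chern class vanishes
on $\bdy M$, because the tangent bundle of a Weinstein neighborhood of $T$ is
trivial as a symplectic bundle. Let
\[
L=\ker\big(H_1(\bdy M;\bR)\to H_1(M;\bR)\big).
\]
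By~(\ref{core.eq}) we have $m\notin L$, so $L$ is a proper subspace.

We claim that if $m'\notin L$ is primitive, and $X_{m'}$ has a symplectic form
$\Omega$ whose canonical spin$^c$ structure extends $\fs$, then
\begin{equation} \label{unit.eq}
\Phi_{\fs}(m')=\pm1 .
\end{equation}
Indeed, any two extensions of $\fs$ differ by a multiple of the Poincar\'e dual
of $T_{m'}$. This is a torsion class, so it pairs to zero with $[\Omega]$. By
(T), the only extension with nonzero invariant is $\fs_\Omega$, and its
invariant is $\pm1$.

The claim applies to every Luttinger slope $\mu+\gamma'$ that is not in $L$.
The remaining classes $\gamma'\in H_1(T;\bZ)\cong\bZ^2$ lie on an affine line,
since $L$ is proper. Thus the affine function
$\gamma'\mapsto\Phi_{\fs}(\mu)+\Phi_{\fs}(\gamma')$ takes only the values
$\pm1$ off a line, and is therefore constant. It follows that $\Phi_{\fs}$
vanishes on $H_1(T;\bZ)$ and that $\Phi_{\fs}(\mu)=\pm1$. Hence
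\[
\Phi_{\fs}(m)=\pm p .
\]
If the transform $X_m$ is symplectic, its canonical spin$^c$ structure extends
$\fs$. Then~(\ref{unit.eq}) applies to $m$ as well, and gives $p=1$.
\hfill$\square$
\medskip

\proof{ of Corollary~\ref{cy.cor}}
One direction is Theorem~\ref{log.thm}. For the other, suppose that $T_m$ is
not essential and that $\Omega$ is any symplectic form inducing the orientation
of $X_m$. Let $\fs'$ be the restriction of $\fs_\Omega$ to $M$. The group
$H_2(\bdy M;\bZ)$ is generated by tori of square zero, so the adjunction
inequality gives $c_1(\fs')|_{\bdy M}=0$. The proof of~(\ref{unit.eq}) shows
that $\Phi_{\fs'}(m)=\pm1$. The Luttinger slopes generate $H_1(\bdy M;\bZ)$, so
$\Phi_{\fs'}(\mu+\gamma')\ne0$ for some $\gamma'$.

Luttinger surgery preserves the number $c_1\cdot[\om]$~\cite{HL}, so this
number is zero on $X_{\mu+\gamma'}$. By (T) and conjugation symmetry, the
canonical spin$^c$ structure is then the only one on $X_{\mu+\gamma'}$ with
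nonzero invariant. Therefore $\fs'=\fs$, and the preceding proof gives $p=1$.
\hfill$\square$
\medskip

\proof{ of Corollary~\ref{cusp.cor}}
By Examples~\ref{nil.ex} and~\ref{cycle.ex}, the complement $M$ of a
neighborhood of $D$ has a Lagrangian collar. The intersection matrix of $D$ is
nondegenerate, so $H_2(X;\bR)\to H_2(X,M;\bR)$ is onto. Hence
$H_1(M;\bR)\cong H_1(X;\bR)=0$.

Choose a loop in $\bdy M$ that crosses a fiber once. It bounds a real $2$-chain
in $M$ and another in $W$. Together these form a cycle in $M\cup W$ whose
intersection number with the fiber is $\pm1$. So Theorem~\ref{replace.thm}
applies.

For the last statement, let $t_a$ and $t_b$ be the right-handed Dehn twists
about a basis of the fiber. They generate $SL(2,\bZ)$ and satisfy
$(t_at_b)^6=1$. So the required boundary monodromy is a positive word in which
both letters occur. The corresponding Lefschetz fibration over the disk is
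simply connected.
\hfill$\square$
\medskip

\proof{ of Theorem~\ref{sum.thm}}
Every diffeomorphism of $T^3$ is isotopic to a linear one. So the two collars
form a neck $T^3\times(-1,1)$, with $M_1$ on the side $t\le0$, on which the two
Lagrangian fibrations are $(t,\phi_1)$ and $(t,\phi_2)$ for linear functions
$\phi_i:T^3\to\bR/\bZ$. Choose $\theta\in H^2(Z;\bR)$ that is nonzero on both
fibers. Represent it by a form $\eta$ that equals a constant form $\theta_0$ of
$T^3$ for $|t|\le\frac34$. After changing the signs of the $\phi_i$ if
necessary, we have $\theta_0\wedge dt\wedge d\phi_i>0$ for $i=1,2$.

Define $\hat\om$ by~(\ref{cut.eq}) on each side, so that $\hat\om=0$ for
$|t|\le\frac14$. Choose $f_1(t)\ge0$ supported in $(-\frac34,\frac14)$ and
positive on $[-\frac12,0]$. Put $f_2(t)=f_1(-t)$ and
\[
\tau=dt\wedge\big(f_1\,d\phi_1+f_2\,d\phi_2\big).
\]
This form is closed and has square zero. It satisfies $\tau\wedge\eta\ge0$,
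with strict inequality on $V=\{|t|\le\frac12\}$. Wherever $\hat\om\ne0$, the
form $\tau$ is pulled back by the fibration belonging to that side, so
$\tau\wedge\hat\om=0$. Lemma~\ref{three.lem} gives a symplectic form on $Z$.

Finally, suppose that $b_1(X_i)=0$ and $T_i$ is essential for $i=1,2$. Then
$H_1(M_i;\bR)=0$, so every loop in $T^3$ bounds on both sides. As in the
previous proof, both fibers are then essential in $Z$.
\hfill$\square$

\begin{rmk} \label{symp.rmk} \rm
For a symplectic torus $C$ of square zero, a similar perturbation handles all
large multiplicities. Near $C$ write
$\om=a\,dq_1\wedge dq_2+d(r^2)\wedge d\phi$, and put
$v=dq_1\wedge dq_2\wedge d\phi$. Let $M$ be the complement of a small
neighborhood of $C$. Suppose that the push-off of $\gamma\in H_1(C;\bZ)$
vanishes in $H_1(M;\bR)$. By Poincar\'e--Lefschetz duality, the constant form
$\iota_\gamma v$ extends to a closed form $\eta$ on $M$. For large $p$ the form
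$\om+\frac ap\eta$ is symplectic on $M$.

Suppose that $m=p\mu+\gamma$ is primitive, and choose linear coordinates
$(x,y,\psi)$ with $\bdy_\psi=m$ and $v=dx\wedge dy\wedge d\psi$. Near $\bdy M$
our form is
\[
\tfrac ap\,\iota_m v+d(r^2)\wedge d\phi
=\tfrac ap\,dx\wedge dy+d(r^2)\wedge(p\,d\psi+k\,dx+l\,dy).
\]
By Example~\ref{multiple.ex} it extends symplectically over $T^2\times D^2$.
Here the size of the perturbation is tied to the fixed area $a$, which is why
$p$ must be large. For a Lagrangian torus the area is itself a small parameter.
\end{rmk}

\begin{question} \rm
Let $C$ be a symplectic torus of square zero in a simply connected symplectic
$4$-manifold. Which logarithmic transforms of small multiplicity along $C$ are
symplectic?
\end{question}

\end{document}
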